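\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title[Large deviations of spectral outliers]{Large deviations of spectral outliers in random lifts and polynomials of random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

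\begin{abstract}
For an arbitrary finite base graph we find the asymptotics, constant included, of the probability that a random $n$-lift has a new eigenvalue at a fixed distance beyond the spectral radius of the universal cover. Friedman and Kohler obtained the order of this probability for Ramanujan base graphs and left the general case open. Our result is a special case of a formula for the probability of any finite pattern of outliers of any self-adjoint matrix polynomial in independent random permutations. Conditionally on such a pattern, all outliers come from one subgraph of bounded size, whose law we identify.

The formula also holds for the uniformly random $d$-regular graph with $d$ fixed. For instance, for small $\varepsilon>0$ the least eigenvalue of this graph is below $-2\sqrt{d-1}-\varepsilon$ with probability of order $n^{-(d-1)}$.
\end{abstract}
\maketitle

\section{Introduction and main results}

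\subsection{Setup and main results}
The spectrum of a large random graph of bounded degree tends to stay close to the spectrum of the tree that covers it. Friedman \cite{F} proved this for random regular graphs. Bordenave and Collins \cite{BC} proved it for random lifts and, more generally, for all polynomials in independent random permutations. These statements fail with a probability that is only polynomially small. The reason is that a bounded subgraph with several cycles, a \emph{tangle} in Friedman's terminology, can push an eigenvalue out of the limiting spectrum.

It is natural to expect that nothing else can do so at any polynomial scale, so that tangles determine the failure probability. This has been confirmed only in special models, and only up to constant factors (see Section \ref{sec:background}). The aim of this article is to prove it in general. As in the work of Basak and Karmakar \cite{BK} on subgraph counts in random regular graphs, the rare event is shown to force a small \emph{core}, and the probability of a core is computed from the near independence of its edges.

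We begin with lifts. For a finite graph $S$, let $\chi(S):=e(S)-v(S)$ be its \emph{excess}. Fix a finite connected graph $B$, with loops and parallel edges allowed, such that $\chi(B)\geq1$. Let $\lambda_B$ be its largest eigenvalue and $\rho_B<\lambda_B$ the spectral radius of its universal cover. A random $n$-lift replaces each vertex of $B$ by $n$ vertices and each edge by an independent uniform matching between the corresponding fibres. Let $\lambda_n^{\rm new}$ be the largest absolute value of an eigenvalue of the lift that is not inherited from $B$.

A \emph{$B$-core} is a finite connected graph $\psi$ with minimum degree at least two and $\chi(\psi)\geq1$, together with a locally injective homomorphism to $B$. Attaching trees extends $\psi$ in a unique way to a cover $\wh\psi$ of $B$. Let $\rho(\psi)$ be the norm of the adjacency operator of $\wh\psi$, and set
\[
\tau_B(x):=\min\{\chi(\psi):\rho(\psi)\geq x\},\qquad \tau_B:=\min\{\chi(\psi):\rho(\psi)>\rho_B\}.
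\]
Let $c_B(x)$ be the sum of $1/|\Aut\psi|$ over the isomorphism classes of $B$-cores attaining $\tau_B(x)$. Isomorphisms are required to commute with the maps to $B$.

\begin{theorem}[Random lifts]\label{thm:lift}
For every $x\in(\rho_B,\lambda_B)$ outside a countable set, the sum defining $c_B(x)$ has finitely many terms and
\[
\P(\lambda_n^{\rm new}\geq x)=(1+O(1/n))\,c_B(x)\,n^{-\tau_B(x)}.
\]
For every sufficiently small $\varepsilon>0$ we have $\P(\lambda_n^{\rm new}\geq\rho_B+\varepsilon)\asymp n^{-\tau_B}$.
\end{theorem}

Our general result allows several outliers at once, located in any gaps of the limiting spectrum. It covers two models.

\smallskip\noindent\textbf{(P) Polynomials in permutations.} Fix $r\geq2$, put $d:=2r$, and let $\mathbf F$ be the free group on $g_1,\dots,g_r$. Fix $\ell\geq1$ and $T=\sum_{|g|\leq\ell}a_g\otimes g$, where $g$ runs over $\mathbf F$ and the $a_g$ are complex $q\times q$ matrices with $a_{g^{-1}}=a_g^*$. A \emph{host} is a finite or countable set $X$ with an action of $\mathbf F$. We draw it as a $d$-regular graph with an edge labelled $i$ from $x$ to $g_ix$. The operator $T_X$ acts on $\ell^2(X;\mathbb C^q)$ by $(T_Xu)(x)=\sum_g a_gu(g^{-1}x)$. The random host $G_n$ on $[n]$ is given by $r$ independent uniform permutations. Subgraphs and isomorphisms respect labels and orientations.

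\smallskip\noindent\textbf{(R) Regular graphs.} Fix $d\geq3$. A \emph{host} is a finite or countable simple $d$-regular graph $X$, the operator $T_X$ is its adjacency operator, and $q=\ell=1$. The random host $G_n$ is uniform among the hosts on $[n]$, where $dn$ is even.

\smallskip
In both models, let $\TT$ be the host that is a tree, and put $\Sigma:=\spec(T_\TT)$ and $\Omega:=\mathbb R\setminus\Sigma$. Let $T_n$ be the restriction of $T_{G_n}$ to the orthogonal complement of the constant functions. Let $\xi_n(I)$ be the number of eigenvalues of $T_n$ in $I$, counted with multiplicity. By \cite{BC} for (P) and \cite{F,Bo} for (R), for every $\varepsilon>0$,
\begin{equation}\label{eq:typical}
\lim_{n\to\infty}\P\big(\dist(\lambda,\Sigma)\leq\varepsilon\text{ for all }\lambda\in\spec(T_n)\big)=1 .
\end{equation}

A \emph{piece} is a finite subgraph $S$ of a host. Its \emph{completion} $\wh S$ is the host obtained by attaching a tree wherever an edge is missing. The spectrum of $T_{\wh S}$ in $\Omega$ consists of isolated eigenvalues of finite multiplicity (Lemma \ref{lem:outliers}). We call them the \emph{outliers} of $S$ and write $\xi_S$ for their counting measure. A \emph{core} is a piece, possibly empty or disconnected, in which all degrees are at least two and no component is a cycle. Its weight is
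\[
w(C):=\frac1{|\Aut C|}\ \text{ in (P)},\qquad w(C):=\frac{\prod_{v\in V(C)}(d)_{\deg_C(v)}}{d^{e(C)}|\Aut C|}\ \text{ in (R)},
\]
where $(d)_j:=d(d-1)\cdots(d-j+1)$.

Fix disjoint compact intervals $I_1,\dots,I_p\subset\Omega$ and positive integers $k_1,\dots,k_p$. Say that a core $C$ \emph{fits} if $\xi_C(I_j)\geq k_j$ for all $j$, and define
\[
\cE:=\{\xi_n(I_j)\geq k_j\text{ for all }j\},\qquad \tau:=\min\{\chi(C):C\text{ fits}\}.
\]
Let $\fM$ be the set of isomorphism classes of cores attaining $\tau$, and put $w(\fM):=\sum_{C\in\fM}w(C)$.

\begin{theorem}[Arbitrary patterns of outliers]\label{thm:main}
Consider either model. If no core fits, then $\cE$ is empty. Otherwise $\fM$ is finite and
\begin{equation}\label{eq:main}
\P(\cE)\leq(1+O(1/n))\,w(\fM)\,n^{-\tau}.
\end{equation}
If no member of $\fM$ has an outlier at an endpoint of one of the $I_j$, then
\begin{equation}\label{eq:main2}
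\P(\cE)=(1+O(1/n))\,w(\fM)\,n^{-\tau}.
\end{equation}
\end{theorem}

There are countably many cores, each with countably many outliers. Hence \eqref{eq:main2} holds whenever the endpoints avoid a fixed countable set. Next we describe $G_n$ on the event $\cE$. We write $I^\delta$ for the closed $\delta$-neighbourhood of $I$.

\begin{theorem}[Conditional structure]\label{thm:cond}
Assume the hypotheses of \eqref{eq:main2}. Fix a compact interval $I$ and $\delta>0$ with $I^\delta\subset\Omega$. Conditionally on $\cE$, with probability $1-O(1/n)$, exactly one subgraph $\mathbf C$ of $G_n$ is a copy of a member of $\fM$, and
\[
\xi_n(I)\leq\xi_{\mathbf C}(I^\delta),\qquad \xi_{\mathbf C}(I)\leq\xi_n(I^\delta).
\]
Moreover, $\P(\mathbf C\cong C\mid\cE)=w(C)/w(\fM)+O(1/n)$ for each $C\in\fM$.
\end{theorem}

In model (R) much of this can be made explicit. Let $\lambda_1\geq\dots\geq\lambda_n$ be the adjacency eigenvalues of $G_n$. Let $\mu(C)$ be the spectral radius of the non-backtracking matrix of $C$, and let $\tau_d$ be the least excess of a connected core with $\mu(C)>\sqrt{d-1}$.

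\begin{theorem}[Uniform regular graphs]\label{thm:reg}
Fix $d\geq3$, put $s:=\lfloor\sqrt{d-1}\rfloor$, and let $\varepsilon>0$ be sufficiently small.
\begin{enumerate}
\item[(i)] $\P(\lambda_n\leq-2\sqrt{d-1}-\varepsilon)\asymp n^{-(d-1)}$.
\item[(ii)] $\P(\lambda_2\geq2\sqrt{d-1}+\varepsilon)\asymp n^{-\tau_d}$, where
\[
\tfrac12\big(d-3+\sqrt{d-1}\big)<\tau_d\leq\tfrac12s(s+3).
\]
If $d-1=s^2$, then $\tau_d=s(s+1)/2$.
\item[(iii)] For an integer $\kappa$ with $\sqrt{d-1}+2<\kappa\leq d+1$, put $x_\kappa:=\kappa-2+\frac{d-1}{\kappa-2}$. Then
\[
\P(\lambda_2\geq x_\kappa-\varepsilon)=(1+O(1/n))\,\frac{((d)_{\kappa-1})^\kappa}{\kappa!\,d^{\kappa(\kappa-1)/2}}\;n^{-\kappa(\kappa-3)/2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In (P), connected cores correspond to conjugacy classes of finitely generated subgroups $H\leq\mathbf F$ of rank $\chi(C)+1\geq2$, and $\wh C$ is the Schreier graph of $\mathbf F/H$. Thus the exponent for a single outlier in $I_1$ is the least value of $\operatorname{rank}(H)-1$ for which $T$ has spectrum in $I_1$ on $\ell^2(\mathbf F/H;\mathbb C^q)$.
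\end{remark}

\begin{remark}
The model and the intervals are fixed throughout, and \eqref{eq:typical} is an input that we do not reprove. We do not determine the asymptotics when a member of $\fM$ has an outlier exactly at an endpoint. We also do not give a closed formula for $\tau_d$ for every $d$.
\end{remark}

\subsection{Background and related results}\label{sec:background}
Friedman \cite{F} proved Alon's second eigenvalue conjecture for several models built from permutations. He bounded the failure probability by $O(n^{-\tau})$ with $\tau$ of order $\sqrt d$, and used tangles to show that his exponent is sharp for most $d$. Friedman and Kohler \cite{FK} extended this work to lifts of a regular graph $B$. Their lower bound has the order given in Theorem \ref{thm:lift}, and their upper bound is shown to match it when $B$ is Ramanujan. Their exponent, the tangle power, equals $\tau_B$ by \eqref{eq:schur} below. Theorem \ref{thm:lift} removes both the Ramanujan and the regularity assumption, treats all levels $x$ outside a countable set, and gives the constant.

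Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} found the order of the tail of the norm for $T=\sum_i(g_i+g_i^{-1})$. The exponent is a staircase function of the level. For general polynomials their method gives failure probability $O(1/n)$. Theorem \ref{thm:main} gives the staircase for every polynomial, in every gap of $\Sigma$. The link between eigenvalues of random lifts and ranks of subgroups goes back to Puder \cite{Pu}.

Rates do not pass from permutation models to model (R) by contiguity. Indeed the exponents differ, since the cheapest tangles in those models use loops or parallel edges. In model (R), Bordenave \cite{Bo} obtained failure probability $n^{-1+o(1)}$. Huang and Yau \cite{HY} obtained $n^{-\omega_d+o(1)}$, in a much narrower window around the edge, for an implicitly defined integer $\omega_d\geq1$. The typical fluctuations are described in \cite{HMY}. To our knowledge, the exact exponents in Theorem \ref{thm:reg} were not known for general $d$.

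Several ingredients below have precedents. Cores, and the pruning that produces them, come from Harel, Mousset and Samotij \cite{HMS} and were developed in \cite{BB,BK}. Splitting an eigenvector into a localized and a flat part is familiar from large deviations for Wigner-type matrices \cite{AB,CDG}. Talagrand's inequality was applied to eigenvalues by Alon, Krivelevich and Vu \cite{AKV}. Finiteness statements for minimal tangles, and the formula for the eigenvalue created by a tangle, appear in \cite{F,FK}. Lemma \ref{lem:extremal}(a) is a non-backtracking analogue of Stanley's bound \cite{St}.

\subsection{Notational conventions}
Implicit constants may depend on all fixed parameters, but not on $n$. We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$. A loop adds two to the degree of its vertex. The set of vertices within distance $t$ of a set $W$ is $N_t(W)$, and $N_t(e)$ refers to the endpoints of an edge $e$. For a $\mathbb C^q$-valued function $u$ we put $\|u\|_\infty:=\max_x|u(x)|$. On $[n]$, the projection onto the orthogonal complement of the constants is $\Pi$. It commutes with $T_{G_n}$. We fix $M$ such that $\|T_X\|\leq M$ for all hosts $X$, and put $K:=d^{\ell+2}$.

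\subsection{Outlines of the proofs}
The argument of \cite{BK} in the localized regime has three parts. The upper tail event forces a small seed. Deleting the edges that contribute little turns the seed into a core. Near independence then gives the probability of each core. We borrow the idea of a seed. Our other two steps resemble theirs, and we measure the contribution of an edge by the eigenvector mass near it.

The first part needs a new argument. The seeds in \cite{BK} come from high moments of a polynomial with nonnegative coefficients, and an outlier is not such a statistic. Suppose that an outlier has an approximate unit eigenvector whose squared entries are all at most $1/L$. To remove this outlier one must change edges carrying a fixed share of the mass. So the graph is at convex distance at least of order $\sqrt L$ from the typical graphs in \eqref{eq:typical}, and this has probability $O(e^{-cL})$. Taking $L$ to be a large multiple of $\log n$, we find that the outlying eigenvectors live on $O(\log n)$ vertices, except with arbitrarily small polynomial probability. These vertices form the seed.

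The seed has bounded excess. Deleting an edge of small mass lowers the excess by one and barely moves the outliers. After boundedly many deletions we reach a core of bounded size. The same deletion step shows that $\fM$ is finite.

For Theorem \ref{thm:reg} we turn the missing degree $d-\deg_C(v)$ into a boundary term, much as the ghost vertex does in \cite{BK}. This leaves a finite-dimensional extremal problem.

\subsection*{Organization of the rest of the paper}
Section \ref{sec:small} collects facts on small subgraphs and their completions. Sections \ref{sec:lower} and \ref{sec:upper} prove the two bounds in Theorem \ref{thm:main}. Section \ref{sec:cond} proves Theorem \ref{thm:cond}, and Section \ref{sec:appl} proves Theorems \ref{thm:lift} and \ref{thm:reg}.

\section{Small subgraphs and their completions}\label{sec:small}

\subsection{Near independence}
In model (R) we use the configuration model. Take a uniform bijection $\sigma:[dn]\to[n]\times[d]$ and, for each $j$, join the half-edges $\sigma(2j-1)$ and $\sigma(2j)$. The result is simple with probability bounded away from zero, and conditionally on being simple it has the law of $G_n$ \cite{Bol}.

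\begin{lemma}\label{lem:count}
The expected number of copies of a fixed core $C$ in $G_n$ is $(1+O(1/n))w(C)n^{-\chi(C)}$.
\end{lemma}
\begin{proof}
There are $(n)_{v(C)}/|\Aut C|$ possible copies on $[n]$. In (P) each is present with probability $\prod_i1/(n)_{e_i}$, where $e_i$ is the number of edges labelled $i$. In (R) each is present with probability $(1+O(1/n))(dn)^{-e(C)}\prod_v(d)_{\deg_C(v)}$. This estimate goes back to McKay \cite{McK}, and is the fixed degree case of \cite[Corollary 2.3]{BK}.
\end{proof}

\begin{lemma}\label{lem:sparse}
For all $A,b>0$ there is $h$ such that, for large $n$, with probability at least $1-n^{-A}$ every set of $s$ vertices, $1\leq s\leq b\log n$, spans fewer than $s+h$ edges.
\end{lemma}
\begin{proof}
Fix a set of $s$ vertices. If it spans $t$ edges, then there are $t$ half-edges at these vertices, on distinct edges, whose partners also lie in the set. There are at most $2^{ds}$ choices of these half-edges. Exposing their partners one at a time shows that each choice succeeds with probability at most $(2s/n)^t$, both in (P) and in the configuration model. The failure probability is therefore at most a constant times
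\[
\sum_{s\leq b\log n}(en/s)^s\,2^{ds}(2s/n)^{s+h}=\sum_{s\leq b\log n}(2^{d+1}e)^s(2s/n)^h .
\]
This is $o(n^{-A})$ if $h$ is large.
\end{proof}

\subsection{Cores}
Every piece $S$ contains a largest core, denoted $\core(S)$. It is obtained by repeatedly deleting vertices of degree at most one and then deleting the components that are cycles. The union of two cores in a host is a core.

\begin{lemma}\label{lem:excess}
\textup{(a)} If $C\subsetneq C'$ are cores, then $\chi(C)<\chi(C')$.

\textup{(b)} If $e$ is an edge of $\core(S)$, then $\chi(\core(S-e))=\chi(\core(S))-1$.
\end{lemma}
\begin{proof}
(a) Each new vertex has degree at least two and meets only new edges. So there are at least as many new edges as new vertices. Equality would force the new part to be a union of cycles disjoint from $C$, which is impossible in a core.

(b) We may assume that $S$ is a core. Each component of $S$ has at least two independent cycles, and each side of a bridge contains a cycle. Hence no component of $S-e$ is a tree. Deleting leaves and cycle components does not change the excess.
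\end{proof}

\subsection{Operators}
If $u$ is supported on a finite set $W$, then $T_Xu$ is determined by the walks of length at most $\ell$ that start in $W$. In particular,
\begin{equation}\label{eq:local}
T_Xu=T_{\wh S}u\qquad\text{if the piece }S\subset X\text{ contains the subgraph induced on }N_\ell(W).
\end{equation}
For an edge $e$ of $X$, put $m_u(e):=\|u\1_{N_\ell(e)}\|^2$. Since $X$ is $d$-regular,
\begin{equation}\label{eq:mass}
\sum_e m_u(e)\leq K\|u\|^2,\qquad m_u(e)\leq K\|u\|_\infty^2 .
\end{equation}

\begin{lemma}\label{lem:perturb}
Let $X,X'$ be hosts on the same vertex set, and let $Z$ be the set of edges of $X$ that are not edges of $X'$. With $m_u$ computed in $X$,
\[
\|(T_X-T_{X'})u\|^2\leq4M^2\sum_{e\in Z}m_u(e).
\]
\end{lemma}
\begin{proof}
Let $W:=\bigcup_{e\in Z}N_\ell(e)$ and $y\notin W$. Every edge of $X$ at a vertex of $N_\ell(\{y\})$ is an edge of $X'$. Both hosts are $d$-regular, so they have the same walks of length at most $\ell$ from $y$. Hence $(T_X-T_{X'})u=(T_X-T_{X'})(u\1_W)$, which has norm at most $2M\|u\1_W\|$.
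\end{proof}

We call $u_1,\dots,u_k$ a \emph{$\delta$-frame} for the real numbers $\theta_1,\dots,\theta_k$ and a self-adjoint operator $Q$ if
\[
\|u_i\|\leq1,\qquad\|(Q-\theta_i)u_i\|\leq\delta,\qquad\Big\|\sum_ic_iu_i\Big\|^2\geq\frac12\sum_i|c_i|^2\quad\text{for all }c\in\mathbb C^k .
\]
A frame in a host $X$ means a frame for $T_X$.

\begin{lemma}\label{lem:frame}
If such a frame exists with $\delta>0$, then for every interval $I$ the spectral projection of $Q$ on $I^{2\sqrt k\delta}$ has rank at least $\#\{i:\theta_i\in I\}$.
\end{lemma}
\begin{proof}
Let $E$ be the complementary projection. If $\theta_i\in I$, then $\|Eu_i\|\leq1/(2\sqrt k)$. So a combination $u=\sum c_iu_i$ of these vectors with $\sum|c_i|^2=1$ has $\|Eu\|\leq1/2<\|u\|$. Thus $1-E$ is injective on their span.
\end{proof}

The next lemma is our pruning step.

\begin{lemma}\label{lem:cut}
Let $S$ be a piece such that $\wh S$ has a $\delta$-frame for $\theta_1,\dots,\theta_k$, and let $Z$ be a nonempty set of edges of $S$. For some $e\in Z$, the host $\wh{S-e}$ has a $(\delta+2M\sqrt{kK/|Z|})$-frame for the same numbers.
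\end{lemma}
\begin{proof}
By \eqref{eq:mass}, some $e=xy\in Z$ has $\sum_im_{u_i}(e)\leq kK/|Z|$. Take an edge $x'y'$ of a disjoint copy of $\TT$, with the same label and orientation in model (P). Replacing $xy$ and $x'y'$ by $xy'$ and $x'y$ turns $\wh S\sqcup\TT$ into $\wh{S-e}$. Extend the $u_i$ by zero on $\TT$ and apply Lemma \ref{lem:perturb}.
\end{proof}

\begin{lemma}\label{lem:outliers}
For every piece $S$, the spectral projection of $T_{\wh S}$ on any component of $\Omega$ has finite rank. Moreover $\xi_S=\xi_{\core(S)}$.
\end{lemma}
\begin{proof}
The switching in the last proof changes the operator by a finite rank operator. Apply it to all edges of $S$ in turn. We find that the direct sum of $T_{\wh S}$ and $e(S)$ copies of $T_\TT$ is a finite rank perturbation of the direct sum of $v(S)$ copies of $T_\TT$. The latter has no spectrum in $\Omega$, which gives the first claim.

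The host $\wh S$ is the disjoint union of $\wh{\core(S)}$, copies of $\TT$, and completions of cycles. So it remains to show that a cycle $C$ has no outlier $\theta$. Let $C_m$ be the cycle that covers $C$ with degree $m$. Then $\wh{C_m}$ covers $\wh C$ with degree $m$, and an eigenvector for $\theta$ pulls back to an eigenvector on $\wh{C_m}$. The completion of $C_m-e$ is $\TT$. Lemmas \ref{lem:frame} and \ref{lem:cut} give $\dist(\theta,\Sigma)\leq4M\sqrt{K/m}$ for every $m$, a contradiction.
\end{proof}

\subsection{The minimizers}
Put $k:=k_1+\dots+k_p$. Say that a core $C$ \emph{$\delta$-fits} if $\xi_C(I_j^\delta)\geq k_j$ for all $j$. We only use values of $\delta$ for which the $I_j^\delta$ are disjoint subsets of $\Omega$.

\begin{lemma}\label{lem:finite}
If $\tau<\infty$, then $\fM$ is finite, and there is $\delta_*>0$ such that every core of excess at most $\tau$ that $\delta_*$-fits belongs to $\fM$.
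\end{lemma}
\begin{proof}
We show by induction on $h=0,\dots,\tau$ that, for some $\delta_h>0$, only finitely many cores of excess at most $h$ $\delta_h$-fit, and all of these fit. For $h=0$ the only core is the empty one, which has no outliers.

Let $1\leq h\leq\tau$. Since $h-1<\tau$, no core of excess at most $h-1$ $\delta_{h-1}$-fits. Suppose that $C$ has excess $h$ and $(\delta_{h-1}/2)$-fits. Choose $k$ orthonormal eigenvectors that witness this, and apply Lemma \ref{lem:cut} with $Z=E(C)$. If $4Mk\sqrt{K/e(C)}\leq\delta_{h-1}/2$, then $\core(C-e)$ $\delta_{h-1}$-fits, by Lemmas \ref{lem:frame} and \ref{lem:outliers}. This core has excess $h-1$, a contradiction.

Hence $e(C)$ is bounded, and there are finitely many such $C$. Outliers are isolated and the $I_j$ are closed. So each of these cores that does not fit also fails to $\delta$-fit for some $\delta>0$. Take $\delta_h\leq\delta_{h-1}/2$ smaller than all these values.
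\end{proof}

\section{The lower bound}\label{sec:lower}
If no core fits, then $\cE$ is empty, because $G_n$ is a core that equals its own completion. From now on we assume $\tau<\infty$. The lower bound rests on the following deterministic statement.

\begin{proposition}\label{prop:plant}
Fix a core $C$, a compact interval $I\subset\Omega$ and $\delta>0$. There is $m$ such that the following holds for large $n$. If $G_n$ contains a copy of $C$ that is not strictly contained in any core of $G_n$ with at most $m$ edges, then $\xi_n(I^\delta)\geq\xi_C(I)$.
\end{proposition}

We first deduce the lower bound in \eqref{eq:main2}. Let $\cS_m$ be the event that $G_n$ contains no core with at most $m$ edges and excess greater than $\tau$. There are finitely many types of such cores, so Lemma \ref{lem:count} gives
\begin{equation}\label{eq:Sm}
\P(\cS_m^c)=O(n^{-\tau-1}).
\end{equation}
Let $N$ be the number of copies of members of $\fM$ in $G_n$. By Lemma \ref{lem:excess}(a), the union of two distinct copies is a core of bounded size and of excess greater than $\tau$. Lemma \ref{lem:count} therefore gives $\E[N(N-1)]=O(n^{-\tau-1})$. Hence $\P(N\geq2)=O(n^{-\tau-1})$, and for each $C\in\fM$,
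\begin{equation}\label{eq:N}
\P(N=1\text{ and the copy has type }C)=w(C)n^{-\tau}+O(n^{-\tau-1}).
\end{equation}

Under the endpoint hypothesis there are $\delta>0$ and compact intervals $I_j'$ with $(I_j')^\delta\subset I_j$ such that $\xi_C(I_j')\geq k_j$ for all $j$ and all $C\in\fM$. On $\cS_m$, no copy of a member of $\fM$ is strictly contained in a core with at most $m$ edges, again by Lemma \ref{lem:excess}(a). So Proposition \ref{prop:plant} shows that, for suitable $m$ and large $n$,
\begin{equation}\label{eq:incl1}
\{N\geq1\}\cap\cS_m\subset\cE .
\end{equation}
The lower bound follows from \eqref{eq:Sm}--\eqref{eq:incl1}.

\begin{proof}[Proof of Proposition \ref{prop:plant}]
Let $k':=\xi_C(I)$, which we may assume is positive. Take $k'$ orthonormal eigenvectors of $T_{\wh C}$ with eigenvalues in $I$, and restrict them to $N_{R-\ell}(V(C))$. The restrictions converge to the eigenvectors as $R\to\infty$. So for a large fixed $R$ they form a $\delta/(2\sqrt{k'})$-frame whose Gram matrix is at least $3/4$ times the identity.

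Let $S$ be the subgraph of $G_n$ induced on the $R$-neighbourhood of the copy of $C$. The number of its edges is bounded by a constant $m$ depending only on $C$, $R$ and $d$. By hypothesis $\core(S)=C$. Every component of $S$ meets $C$, so $\wh S=\wh C$. By \eqref{eq:local}, our vectors form a frame in $G_n$ with the same error.

Now apply $\Pi$. This does not increase norms or errors. Since the supports are bounded, it changes the Gram matrix by $O(1/n)$. We obtain a $\delta/(2\sqrt{k'})$-frame for $T_n$, and Lemma \ref{lem:frame} applies.
\end{proof}

\section{The upper bound}\label{sec:upper}
The main result of this section says that outliers force a core of bounded size. The core may be required to contain a prescribed one, which will be needed for Theorem \ref{thm:cond}.

\begin{proposition}[Existence of a core]\label{prop:core}
Fix $k\geq1$, $m_0\geq0$, $A>0$ and $0<\delta<\varepsilon\leq1$. There is $m$ such that, for large $n$, the following holds with probability at least $1-n^{-A}$.

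Let $Y\subset G_n$ be any core with at most $m_0$ edges. Let $\theta_1,\dots,\theta_k$ be the eigenvalues of any $k$ orthonormal eigenvectors of $T_n$, and assume $\dist(\theta_i,\Sigma)\geq\varepsilon$ for all $i$. Then there is a core $C$ with $Y\subset C\subset G_n$ and $e(C)\leq m$ such that
\[
\xi_C(I^\delta)\geq\#\{i:\theta_i\in I\}
\]
for every interval $I$ at distance at least $\varepsilon$ from $\Sigma$.
\end{proposition}

\begin{proof}[Proof of \eqref{eq:main}]
Choose $\varepsilon\leq1$ smaller than the distance from $\bigcup_jI_j$ to $\Sigma$, and $\delta<\min\{\varepsilon,\delta_*\}$. Apply Proposition \ref{prop:core} with $Y=\emptyset$ and $A=\tau+1$. Outside its exceptional event, $\cE$ implies that $G_n$ contains a core with at most $m$ edges that $\delta_*$-fits. On $\cS_m$ this core has excess at most $\tau$, so it belongs to $\fM$ by Lemma \ref{lem:finite}. Hence
\begin{equation}\label{eq:incl2}
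\P(\cE\cap\{N=0\})=O(n^{-\tau-1}),
\end{equation}
and \eqref{eq:main} follows from Lemma \ref{lem:count}.
\end{proof}

Together with Section \ref{sec:lower}, this proves Theorem \ref{thm:main} once Proposition \ref{prop:core} is established.

\subsection{Proof of Proposition \ref{prop:core}}
The next lemma provides the seed. Its proof is deferred to Section \ref{sec:loc}.

\begin{lemma}[Localization]\label{lem:loc}
Fix $k\geq1$ and $\varepsilon,\delta\in(0,1]$. There are $b,c>0$ such that, for large $n$ and $1\leq L\leq\sqrt n$, the following holds with probability at least $1-be^{-cL}$.

Let $u_1,\dots,u_k$ be any orthonormal eigenvectors of $T_n$ whose eigenvalues $\theta_i$ satisfy $\dist(\theta_i,\Sigma)\geq\varepsilon$. Let $V_0$ be any set of at most $L$ vertices. Then there is $W\supset V_0$ with $|N_\ell(W)|\leq bL$ such that, for all $i$,
\[
\|u_i\1_{W^c}\|\leq\delta,\qquad\|(T_{G_n}-\theta_i)(u_i\1_W)\|\leq\delta .
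\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Put $\delta_1:=\delta/(4\sqrt k)$. Apply Lemma \ref{lem:loc} with $\delta_1$ in place of $\delta$ and with $L:=(A+1)c^{-1}\log n$. Apply Lemma \ref{lem:sparse} to sets of at most $bL$ vertices, with exponent $A+1$, and let $h$ be the resulting constant. For large $n$ both conclusions hold with probability at least $1-n^{-A}$, and we assume that they do.

Take $V_0:=V(Y)$, and let $S$ be the subgraph induced on $N_\ell(W)$. Then $Y\subset\core(S)$ and $\chi(\core(S))<h$. The Gram matrix of the vectors $u_i\1_W$ differs from the identity by at most $k\delta_1^2\leq1/2$ in norm. By \eqref{eq:local}, these vectors form a $\delta_1$-frame in $\wh S$.

Choose an integer $m_1$ with $2Mh\sqrt{kK/m_1}\leq\delta_1$. While $\core(S)$ has at least $m_1$ edges outside $Y$, apply Lemma \ref{lem:cut} to the set of these edges and replace $S$ by $S-e$. The inclusion $Y\subset\core(S)$ is preserved. By Lemma \ref{lem:excess}(b), the process stops after fewer than $h$ steps. At that point $\wh S$ has a $2\delta_1$-frame for $\theta_1,\dots,\theta_k$, and $C:=\core(S)$ has at most $m:=m_0+m_1$ edges. Lemmas \ref{lem:frame} and \ref{lem:outliers} finish the proof.
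\end{proof}

\subsection{Proof of Lemma \ref{lem:loc}}\label{sec:loc}
We first rule out flat approximate eigenvectors. Given $\varepsilon,\eta>0$, let $\mathcal F(\varepsilon,\eta)$ be the event that there are a vector $z\neq0$ orthogonal to the constants and a real number $\theta$ with
\begin{equation}\label{eq:flat}
\dist(\theta,\Sigma)\geq\varepsilon,\qquad\|(T_n-\theta)z\|\leq\frac\varepsilon4\|z\|,\qquad\|z\|_\infty^2\leq\eta\|z\|^2 .
\end{equation}

\begin{lemma}\label{lem:flat}
For each $\varepsilon>0$ there are $b,c>0$ such that $\P(\mathcal F(\varepsilon,\eta))\leq be^{-c/\eta}$ for all large $n$ and all $\eta>0$.
\end{lemma}

We use the convex distance inequality for permutations. It is due to Talagrand \cite{Ta} for one symmetric group and to McDiarmid \cite{McD} for products. Let $\sigma$ be uniform on a finite product of symmetric groups, and view it as the list $(\sigma(j))_j$ of all its values. For a nonempty subset $\cA$ of the product, define
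\[
d_{\rm T}(\sigma,\cA):=\sup_{\alpha\geq0,\ \|\alpha\|_2\leq1}\ \min_{\sigma'\in\cA}\ \sum_j\alpha_j\1\{\sigma(j)\neq\sigma'(j)\}.
\]
Then there is an absolute constant $c_0>0$ such that, for all $t\geq0$,
\begin{equation}\label{eq:tal}
\P(\cA)\,\P(d_{\rm T}(\sigma,\cA)\geq t)\leq e^{-c_0t^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
In (P), let $\sigma$ be the $r$-tuple of permutations. In (R), let $\sigma$ be the bijection of the configuration model. Each edge of the resulting graph $G_\sigma$ is determined by one coordinate of $\sigma$ in (P) and by two in (R). Each coordinate belongs to exactly one edge.

Let $\cA$ be the set of $\sigma'$ for which $G_{\sigma'}$ is a host and the spectrum of $T_{G_{\sigma'}}$ on the complement of the constants lies within $\varepsilon/2$ of $\Sigma$. By \eqref{eq:typical}, $\P(\cA)$ is bounded away from zero for large $n$.

Suppose that $G_\sigma$ is a host satisfying \eqref{eq:flat}, with $\|z\|=1$. Give each coordinate the weight $m_z(e)$, computed in $G_\sigma$, where $e$ is its edge. By \eqref{eq:mass}, the sum of the squared weights is at most $2K^2\eta$. For every $\sigma'\in\cA$ we have $\|(T_{G_{\sigma'}}-\theta)z\|\geq\varepsilon/2$, and therefore $\|(T_{G_\sigma}-T_{G_{\sigma'}})z\|\geq\varepsilon/4$. An edge of $G_\sigma$ that is missing from $G_{\sigma'}$ has a coordinate on which $\sigma$ and $\sigma'$ differ. By Lemma \ref{lem:perturb}, the coordinates on which they differ thus have total weight at least $\varepsilon^2/(64M^2)$. The weights do not depend on $\sigma'$, so
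\[
d_{\rm T}(\sigma,\cA)\geq\frac{\varepsilon^2}{64M^2K\sqrt{2\eta}} .
\]
Now apply \eqref{eq:tal}. In (R), conditioning on simplicity costs a further constant factor.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
Fix an integer $J$ with $2M\sqrt{k/J}\leq\varepsilon\delta/8$, and put $\eta:=16/(\delta^2L)$. By Lemma \ref{lem:flat}, it suffices to prove the conclusion when $\mathcal F(\varepsilon,\eta)$ does not occur. Write $Q:=T_{G_n}$, and let
\[
W_0:=V_0\cup\Big\{x:\sum_i|u_i(x)|^2>1/L\Big\},
\]
so that $|W_0|\leq(k+1)L$.

The sets $R_j:=N_{2\ell(j+1)}(W_0)\setminus N_{2\ell j}(W_0)$, for $0\leq j<J$, are disjoint. So one of them satisfies $\sum_i\|u_i\1_{R_j}\|^2\leq k/J$. For this $j$, put $W:=N_{2\ell j+\ell}(W_0)$. Then $|N_\ell(W)|\leq(k+1)d^{2\ell J+1}L$.

The $(x,y)$ entry of the commutator $[Q,\1_W]$ vanishes unless $x$ and $y$ are within distance $\ell$ and exactly one of them lies in $W$. This forces $y\in R_j$. Since $Qu_i=\theta_iu_i$, we get
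\begin{equation}\label{eq:comm}
\|(Q-\theta_i)(u_i\1_{W^c})\|=\|(Q-\theta_i)(u_i\1_W)\|=\|[Q,\1_W](u_i\1_{R_j})\|\leq2M\sqrt{k/J}\leq\frac{\varepsilon\delta}8 .
\end{equation}

It remains to bound $\|u_i\1_{W^c}\|$. Let $z_i:=\Pi(u_i\1_{W^c})$. Since $\Pi u_i=u_i$, the difference $z_i-u_i\1_{W^c}$ equals $(1-\Pi)(u_i\1_W)$. This is a constant function whose value has norm at most $\sqrt{|W|}/n$. As $|W|=O(L)$ and $L\leq\sqrt n$, for large $n$ we obtain
\[
\|z_i\|_\infty\leq2L^{-1/2},\qquad\|z_i-u_i\1_{W^c}\|\leq\sqrt{|W|/n}\leq\delta/2 .
\]
By \eqref{eq:comm}, we also have $\|(T_n-\theta_i)z_i\|\leq\varepsilon\delta/8$. If $\|z_i\|\geq\delta/2$, then $z_i$ and $\theta_i$ satisfy \eqref{eq:flat}, which we have excluded. Hence $\|z_i\|<\delta/2$, and so $\|u_i\1_{W^c}\|\leq\delta$.
\end{proof}

\section{Conditional structure}\label{sec:cond}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
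By \eqref{eq:main2}, an event of probability $O(n^{-\tau-1})$ has conditional probability $O(1/n)$ given $\cE$. By \eqref{eq:Sm}, \eqref{eq:incl1}, \eqref{eq:incl2} and the bound on $\P(N\geq2)$, the symmetric difference of $\cE$ and $\{N=1\}$ is such an event. This gives the uniqueness of $\mathbf C$, and its law follows from \eqref{eq:N}.

For any fixed $m$ we may also assume $\cS_m$. Then $\mathbf C$ is not strictly contained in a core with at most $m$ edges, so Proposition \ref{prop:plant} gives $\xi_{\mathbf C}(I)\leq\xi_n(I^\delta)$.

For the other inequality we may decrease $\delta$ so that $\delta<\varepsilon:=\min\{1,\dist(I,\Sigma)\}$. Apply Proposition \ref{prop:core} with $A=\tau+1$ and $m_0=\max_{C\in\fM}e(C)$, for each of the finitely many values $k=\xi_C(I^\delta)+1$ with $C\in\fM$. Suppose that $\xi_n(I)>\xi_{\mathbf C}(I^\delta)$. Taking $Y=\mathbf C$, we obtain a core $C'\supset\mathbf C$ of bounded size with $\xi_{C'}(I^\delta)>\xi_{\mathbf C}(I^\delta)$. Then $C'\neq\mathbf C$, which is impossible on $\cS_m$ for large $m$.
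\end{proof}

\section{Lifts and regular graphs}\label{sec:appl}

\subsection{Proof of Theorem \ref{thm:lift}}
Orient and number the edges of $B$, so that edge $i$ goes from $b_i$ to $b_i'$ for $1\leq i\leq r:=e(B)$. With $E_{b,b'}$ denoting matrix units, put
\[
T:=\sum_{i=1}^r\big(E_{b_i',b_i}\otimes g_i+E_{b_i,b_i'}\otimes g_i^{-1}\big).
\]
For a host $X$, let $B\times X$ be the graph on $V(B)\times X$ with an edge from $(b_i,x)$ to $(b_i',g_ix)$ for all $i$ and $x$. It covers $B$, and its adjacency operator is $T_X$. In particular $B\times G_n$ is the random lift and $\|T_n\|=\lambda_n^{\rm new}$. Also $\|T_\TT\|=\rho_B$, since $B\times\TT$ is a disjoint union of universal covers of $B$.

Apply Theorem \ref{thm:main} to the polynomial $T^2$, with one interval $[x^2,M^2+1]$ and $k_1=1$, where $M$ bounds all the norms $\|T_X\|$. Then $\cE=\{\lambda_n^{\rm new}\geq x\}$, and a core $C$ fits exactly when $\|T_{\wh C}\|\geq x$. The endpoint hypothesis holds for all but countably many $x$. It remains to identify the minimizers.

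The projection $B\times\wh C\to\wh C$ is a bijection on edges, and the edges of $\wh C$ outside $C$ are bridges. So every cycle of $B\times\wh C$ lies over $C$. Hence all but finitely many components of $B\times\wh C$ are trees. Each of the others has the form $\wh\psi$, where $\psi$ lies over $C$ and is either a cycle or a $B$-core.

Conversely, such a graph $\psi$ becomes a piece $S$ of model (P) when its edges are labelled by their images in $B$. The same reasoning shows that $\wh\psi$ is a component of $B\times\wh S$. Two consequences follow. If $\psi$ is a cycle, then $\rho(\psi)\leq\rho_B$, by Lemma \ref{lem:outliers}. If $\psi$ is a $B$-core with $\rho(\psi)\geq x$, then it is a core that fits.

Now let $C$ be any core that fits. By the above, some $B$-core $\psi$ over $C$ has $\rho(\psi)\geq x$. The image of $\psi$ in $C$ is a core with as many edges as $\psi$ and at most as many vertices. By Lemma \ref{lem:excess}(a), $\chi(\psi)\leq\chi(C)$, with equality only if $\psi$ maps isomorphically onto $C$. Therefore $\tau=\tau_B(x)$, and $\fM$ consists of the $B$-cores attaining $\tau_B(x)$. The two notions of isomorphism agree, because the label and orientation of an edge determine the images of its endpoints in $B$. This proves the first assertion. Note that $\tau_B(x)$ is finite, since removing the pendant trees of $B$ leaves a $B$-core $\psi$ with $\wh\psi=B$.

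For the second assertion, let $\psi_0$ attain $\tau_B$. Then $\tau_B(x)=\tau_B$ for all $x\in(\rho_B,\rho(\psi_0))$. The probability is monotone in $x$, and each such $x$ lies between two non-exceptional values in the same interval. \qed

\subsection{Proof of Theorem \ref{thm:reg}}
For a finite graph $C$ with adjacency matrix $A_C$ and degree matrix $D_C$, put $H_C(t):=(t^2-1)\mathrm{Id}-tA_C+D_C$. For real $u$,
\[
\langle u,H_C(t)u\rangle=(t^2-1)\sum_vu_v^2+\sum_{vv'\in E(C)}(u_v^2+u_{v'}^2-2tu_vu_{v'}).
\]
Suppose that $C$ is connected with minimum degree at least two. By the Ihara--Bass formula \cite{Ba}, $\mu(C)$ is the largest real root of $\det H_C(t)$. The matrix $H_C(t)$ is positive definite for $t>\mu(C)$. So $H_C(\mu(C))$ is positive semidefinite and singular, and it has a positive null vector by the Perron--Frobenius theorem.

Every $\theta\in\Omega$ can be written uniquely as $\theta=t+(d-1)/t$ with $|t|>\sqrt{d-1}$. In $\wh C$, a vertex $v$ of $C$ is joined to the roots of $d-\deg_C(v)$ trees in which each vertex has $d-1$ children. The resolvent of such a tree at $\theta$ has root entry $1/t$. This is the solution of $\gamma=1/(\theta-(d-1)\gamma)$ that vanishes at infinity. The Schur complement of $\theta-T_{\wh C}$ on $V(C)$ is therefore $\theta-A_C-(d-D_C)/t=H_C(t)/t$. Hence
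\begin{equation}\label{eq:schur}
t+\frac{d-1}t\ \text{ is an outlier of }C\quad\Longleftrightarrow\quad\det H_C(t)=0\qquad\big(|t|>\sqrt{d-1}\big).
\end{equation}
The same computation applies to $B$-cores when $B$ is $d$-regular.

\begin{lemma}\label{lem:extremal}
Let $C$ be a connected simple graph with minimum degree at least two and $\mu:=\mu(C)>1$.

\textup{(a)} $2\chi(C)\geq(\mu-1)(\mu+2)$, with equality only if $C$ is complete.

\textup{(b)} If $C$ is bipartite, then $\chi(C)\geq\mu^2-1$.
\end{lemma}
\begin{proof}
Let $u$ be a positive null vector of $H_C(\mu)$ with $\sum_vu_v=1$. Put $y_v:=\deg_C(v)-2\geq0$, so that $\sum_vy_v=2\chi(C)$ and
\begin{equation}\label{eq:null}
\mu(A_Cu)_v=(\mu^2+1+y_v)u_v .
\end{equation}

(a) Summing \eqref{eq:null} over $v$ gives $\sum_vy_vu_v=\mu-1$. Next multiply \eqref{eq:null} by $y_v$ and sum. Since $C$ is simple, $(A_Cy)_v\leq2\chi(C)-y_v$. With the Cauchy--Schwarz inequality we get
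\[
\mu\big(2\chi(C)-(\mu-1)\big)\geq(\mu^2+1)(\mu-1)+(\mu-1)^2=\mu(\mu-1)(\mu+1).
\]
This is the stated bound. Equality forces $y_v=\mu-1>0$ and $(A_Cy)_v=2\chi(C)-y_v$ for all $v$, so $C$ is complete.

(b) Let $V_1,V_2$ be the two sides, and put $U_j:=\sum_{V_j}u_v$, $Y_j:=\sum_{V_j}y_v$ and $P_j:=\sum_{V_j}y_vu_v$. Summing \eqref{eq:null} over $V_1$ gives $\mu(P_2+2U_2)=(\mu^2+1)U_1+P_1$, and symmetrically for $V_2$. Since $\mu>1$, these two equations yield $P_1=\mu U_2-U_1$ and $P_2=\mu U_1-U_2$. Multiplying \eqref{eq:null} by $y_v$ and summing over $V_1$ gives
\[
\mu U_2Y_1\geq(\mu^2+1)P_1+P_1^2/U_1 .
\]
With $\beta:=U_2/U_1$, this reads $Y_1\geq\mu^2-1+\mu(\beta-1/\beta)$. By symmetry, $Y_2\geq\mu^2-1+\mu(1/\beta-\beta)$. Add the two inequalities.
\end{proof}

We need one more observation. Suppose that $t>1$ and that $H_C(t)$ has a null vector equal to $1$ at two vertices. Let $C^+$ be obtained by adding a new vertex adjacent to these two. Giving it the value $2t/(t^2+1)$ makes the quadratic form of $H_{C^+}(t)$ equal to $2-4t^2/(t^2+1)<0$. Thus
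\begin{equation}\label{eq:plus}
\mu(C^+)>t,\qquad\chi(C^+)=\chi(C)+1 .
\end{equation}

When only one outlier is required, every minimizer is connected. As in the proof of Theorem \ref{thm:lift}, the exponents in (i) and (ii) are then the least excess of a connected core with an outlier below, respectively above, $\Sigma$.

\smallskip\noindent\emph{Part} (i). Suppose that a connected core $C$ has a negative outlier. By \eqref{eq:schur}, $H_C(-t)$ has a real null vector $u$ for some $t>\sqrt{d-1}$. Let $C'$ be the spanning bipartite subgraph formed by the edges $vv'$ with $u_vu_{v'}<0$. The omitted edges contribute nonnegative terms to the form of $H_C(-t)$. Hence $\langle|u|,H_{C'}(t)|u|\rangle\leq0$.

Eliminating a leaf by a Schur complement, with pivot $t^2>0$, turns $H_{C'}(t)$ into the corresponding matrix of the graph without that leaf. An isolated vertex contributes the positive entry $t^2-1$. So some connected bipartite subgraph $C''$ of $C$, with minimum degree at least two, has $\mu(C'')\geq t$. By Lemma \ref{lem:extremal}(b),
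\[
\chi(C)\geq\chi(C'')\geq t^2-1>d-2 .
\]

For the converse, $K_{2,d}$ has excess $d-2$. The matrix $H_{K_{2,d}}(\sqrt{d-1})$ has a null vector equal to $1$ on the $d$ vertices of degree two and to $d/(2\sqrt{d-1})$ on the other two. Join a new vertex to two vertices of degree two. The result is bipartite, has maximum degree $d$ and excess $d-1$, and has a positive outlier by \eqref{eq:schur} and \eqref{eq:plus}. Its completion is bipartite, so it also has a negative outlier.

\smallskip\noindent\emph{Part} (ii). By \eqref{eq:schur}, the exponent is $\tau_d$. Lemma \ref{lem:extremal}(a) gives the lower bound on $\tau_d$. The complete graph $K_\kappa$ has $\mu=\kappa-2$ and excess $\kappa(\kappa-3)/2$. Taking $\kappa=s+3\leq d+1$ gives the upper bound. If $d-1=s^2$, then $s\geq2$ and the lower bound becomes $\tau_d\geq s(s+1)/2$. This value is attained by applying \eqref{eq:plus} to $K_{s+2}$, with $t=s$ and the constant vector. The resulting graph has maximum degree $s+2\leq d$.

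\smallskip\noindent\emph{Part} (iii). By \eqref{eq:schur} and Lemma \ref{lem:extremal}(a), the only minimizer for the interval $[x_\kappa,d+1]$ is $K_\kappa$. By Lemma \ref{lem:finite}, it remains the only minimizer for $[x_\kappa-\varepsilon,d+1]$ when $\varepsilon$ is small. For small $\varepsilon$ neither endpoint is an outlier of $K_\kappa$. So \eqref{eq:main2} applies, with $w(\fM)=w(K_\kappa)$. \qed

\begin{thebibliography}{99}
\bibitem{AKV} N. Alon, M. Krivelevich and V. H. Vu, \emph{On the concentration of eigenvalues of random symmetric matrices}, Israel J. Math. 131 (2002).
\bibitem{AB} F. Augeri and A. Basak, \emph{Large deviations of the largest eigenvalue of supercritical sparse Wigner matrices}, arXiv preprint (2023).
\bibitem{BB} A. Basak and R. Basu, \emph{Upper tail large deviations of regular subgraph counts in Erd\H{o}s--R\'enyi graphs in the full localized regime}, Comm. Pure Appl. Math. 76 (2023).
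\bibitem{BK} A. Basak and S. Karmakar, \emph{Upper tail large deviations of regular subgraph counts in sparse random regular graphs}, arXiv:2610.31590.
\bibitem{Ba} H. Bass, \emph{The Ihara--Selberg zeta function of a tree lattice}, Internat. J. Math. 3 (1992).
\bibitem{Bol} B. Bollob\'as, \emph{A probabilistic proof of an asymptotic formula for the number of labelled regular graphs}, European J. Combin. 1 (1980).
\bibitem{Bo} C. Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).
\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem{CDG} N. A. Cook, R. Ducatez and A. Guionnet, \emph{Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices}, arXiv preprint (2023).
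\bibitem{F} J. Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008).
\bibitem{FK} J. Friedman and D. Kohler, \emph{On the relativized Alon second eigenvalue conjecture}, I--VI, arXiv preprints (2019).
\bibitem{HMS} M. Harel, F. Mousset and W. Samotij, \emph{Upper tails via high moments and entropic stability}, Duke Math. J. 171 (2022).
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.
\bibitem{HY} J. Huang and H.-T. Yau, \emph{Spectrum of random $d$-regular graphs up to the edge}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{McD} C. McDiarmid, \emph{Concentration for independent permutations}, Combin. Probab. Comput. 11 (2002).
\bibitem{McK} B. D. McKay, \emph{Subgraphs of random graphs with specified degrees}, Congr. Numer. 33 (1981).
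\bibitem{Pu} D. Puder, \emph{Expansion of random graphs: new proofs, new results}, Invent. Math. 201 (2015).
\bibitem{St} R. P. Stanley, \emph{A bound on the spectral radius of graphs with $e$ edges}, Linear Algebra Appl. 87 (1987).
\bibitem{Ta} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 81 (1995).
\end{thebibliography}
\end{document}
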